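# Finite Coverings and Fibrations

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask when a map $f\colon M\to B$ of closed smooth manifolds, with $B$ aspherical, becomes homotopic to a fibre bundle after passing to finite coverings. Suppose that $\pi_1(M)$ is residually finite, virtually torsion-free and satisfies the Farrell–Jones conjectures, that $\pi_i(M)=0$ for $2\le i<\dim B$, and that $\dim M$ is large compared with $\dim B$. We prove that finite domination of the homotopy fibre is then the only obstruction. The condition on higher homotopy groups is automatic for maps to surfaces and for maps between aspherical manifolds. The bundle can be taken smooth if $\pi_1(B)$ is good and either $\dim B\le4$ or the fibre has even dimension. Examples show that the coverings, the condition on higher homotopy groups and the parity condition are all needed.

*Mathematics Subject Classification (2020):* 55R10, 57N37, 19D10, 57R67.

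## Introduction

Browder and Levine [BL66] studied the question of when a map from a closed manifold of dimension at least six to the circle is homotopic to a fibre bundle. For a simply connected homotopy fibre they found that it is enough for this fibre to be homotopy finite. Farrell [Fa71] admitted arbitrary fundamental groups. Obstructions in algebraic $K$-theory then appear, and they are complete.

Much less is known for other base spaces. Casson [Ca67] and Quinn [Qu70] treated block bundles by surgery, and Burghelea, Lashof and Rothenberg [BLR75] set up an obstruction theory for passing from block bundles to bundles. Steimle [St07] defined torsion obstructions $\theta(f)$ and $\tau(f)$ over general bases, which were developed further in [FLS10]. They are complete over the circle, but in general only necessary. Later work decides weaker forms of the problem: fibering after multiplying $M$ by a disc [St12], and approximate fibering over aspherical bases [FLS18]. For block bundles over such bases see also [FJ89, Theorem 10.7] and [QS25].

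Farrell, Lück and Steimle ask which further obstructions there are to an actual bundle when $B$ is aspherical, and whether any remain when $M$ is aspherical too [FLS10, §12]. The difficulty is that the passage from block bundles to bundles is governed by concordance spaces. Their homotopy groups are infinitely generated already for tori [Ha78].

In this paper we address these questions up to finite coverings. A *finite covering of* $f\colon M\to B$ is a lift $f'\colon M'\to B'$ of $f$ to connected finite coverings of $M$ and $B$. We say that $f$ *virtually fibres*, topologically or smoothly, if some finite covering of $f$ is homotopic to the projection of a topological or smooth bundle of closed manifolds. Farrell–Jones groups and good groups are recalled in Section 1.1.

**Theorem A.** *Let $f\colon M\to B$ be a map of closed connected smooth manifolds, where $B$ is aspherical of dimension $k\ge1$. Put $d=\dim M-k$ and assume:*

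- *(a) $\pi_1(M)$ is a residually finite, virtually torsion-free Farrell–Jones group;*
- *(b) $\pi_i(M)=0$ for $2\le i<k$;*
- *(c) $d\ge\max(2k+7,\,3k+4)$.*

*Then $f$ virtually fibres topologically if and only if its homotopy fibre is finitely dominated. In that case $f$ virtually fibres smoothly, provided that $\pi_1(B)$ is good and that $d$ is even or $k\le4$.*

Condition (a) holds, for example, for virtually polycyclic groups, for virtually compact special groups and for subgroups of $GL_n(\mathbb Z)$. Two special cases are worth stating.

**Corollary.** *Let $M$ be a closed connected smooth manifold satisfying (a).*

1. *If $\dim M\ge13$, a map from $M$ to a closed aspherical surface virtually fibres smoothly if and only if its homotopy fibre is finitely dominated.*
2. *If $M$ is aspherical and (c) holds, a map from $M$ to a closed aspherical smooth $k$-manifold virtually fibres topologically if and only if its homotopy fibre is finitely dominated.*

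The next theorem shows that three features of Theorem A cannot be removed.

**Theorem B.** *There are maps $f\colon M\to B$ of each of the following kinds. They satisfy (a), have finitely dominated homotopy fibre, and $\dim M$ may be taken arbitrarily large.*

1. *$B=T^2$, and $f$ is not homotopic to a topological bundle.*
2. *$B=T^3$, the homotopy fibre is simply connected, and $f$ does not virtually fibre topologically.*
3. *$k=5$, the group $\pi_1(B)$ is good, (b) holds, $d$ is odd, and $f$ does not virtually fibre smoothly.*

In all three cases $\mathrm{Wh}(\pi_1M)=0$ and $\chi(B)=0$, so $\theta(f)$ and $\tau(f)$ vanish. Condition (c) comes from Igusa's stability theorem, and we do not know whether it is necessary. Nor do we know whether the parity condition is needed when $M$ is aspherical.

We now describe the idea. The concordance obstructions need not vanish, but each of them is supported on finitely many non-trivial loops, and a sufficiently deep covering unwraps these loops. For the circle this is the classical squeezing argument used by Kirby and by Hatcher [Ha78]. Its algebraic counterpart is the vanishing of large Frobenius operators on Nil-terms, for which see [GKM08]. Our main step carries this vanishing from the circle to every residually finite torsion-free Farrell–Jones group, by applying the assembly map to the colimit over all coverings at once. A trace computation then extends it to spaces that are not aspherical.

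Chapter 1 recalls the tools and constructs the transfers. Chapter 2 proves the vanishing result. Chapter 3 produces a block bundle and straightens it in a finite covering. Chapter 4 treats smooth structures and finishes the proof of Theorem A. Chapter 5 contains the examples.

## 1 Transfers

This chapter collects known facts about Farrell–Jones groups and concordances, and records how concordances behave under finite coverings. Throughout, $I=[0,1]$, and $A(X)$ is Waldhausen's algebraic $K$-theory spectrum of a space $X$.

### 1.1 Towers and Farrell–Jones groups

**Definition 1.1.** A *tower* in a group $G$ is a non-empty set $\mathcal T$ of normal subgroups of finite index which is closed under finite intersections and has trivial intersection. If $X$ is connected with $\pi_1(X)=G$, we write $X_H\to X$ for the covering that belongs to $H\in\mathcal T$.

A group has a tower exactly when it is residually finite. For $H\in\mathcal T$, the members of $\mathcal T$ contained in $H$ form a tower in $H$.

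By a *Farrell–Jones group* we mean a group that satisfies the Farrell–Jones conjectures with coefficients in $K$-, $L$- and $A$-theory. This class is closed under subgroups. It contains the hyperbolic groups, the CAT(0) groups, the virtually polycyclic groups and $GL_n(\mathbb Z)$. We use the following consequences [Lü25], [ELPUW18].

**Theorem 1.2.** *Let $G$ be a torsion-free Farrell–Jones group.*

1. *The groups $\mathrm{Wh}(G)$, $\widetilde K_0(\mathbb ZG)$ and $K_i(\mathbb ZG)$ for $i<0$ vanish.*
2. *The assembly map $BG_+\wedge\mathbb L(\mathbb Z)\to\mathbb L(\mathbb ZG)$ is an equivalence.*
3. *The map $\operatorname{hocolim}_{G/C}A(EG\times_GG/C)\to A(BG)$ is an equivalence, where $G/C$ runs through the orbits with trivial or infinite cyclic stabilizers.*

Statement 3 is usually made for non-connective $A$-theory. By statement 1, applied to all subgroups, it holds for connective $A$-theory as well.

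A group $\Gamma$ is *good* in the sense of Serre if the following holds for every subgroup $\Gamma'$ of finite index and every finite $\Gamma'$-module $V$: each class in $H^i(\Gamma';V)$ with $i\ge1$ restricts to zero on some subgroup of finite index. Surface groups, polycyclic groups and virtually compact special groups are good; for the last class see [MZ16].

### 1.2 Concordances and the Whitehead spectrum

For a compact manifold $N$, let $C(N)$ be the group of homeomorphisms of $N\times I$ that fix $N\times0\cup\partial N\times I$ pointwise. The *Whitehead spectrum* of a space is defined by the cofibre sequence
$$X_+\wedge A(*)\longrightarrow A(X)\longrightarrow\mathbf{Wh}(X),\tag{1}$$
whose first map is the assembly map. We have $\pi_j\mathbf{Wh}(X)=0$ for $j\le0$, and $\pi_1\mathbf{Wh}(X)$ is the Whitehead group.

The next theorem combines the stable parametrized $h$-cobordism theorem [WJR13] with Igusa's stability theorem [Ig88]. We need the topological form of the latter, due to Burghelea and Lashof; see [WJR13, §1.4].

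**Theorem 1.3.** *For a compact smoothable manifold $N$ there is a natural isomorphism*
$$\operatorname{colim}_p\pi_qC(N\times I^p)\cong\pi_{q+2}\mathbf{Wh}(N).$$
*If $\dim N\ge\max(2k+7,3k+4)$ and $q\le k-2$, then $\pi_qC(N)\to\pi_{q+2}\mathbf{Wh}(N)$ is an isomorphism.*

A concordance of $N$ has a unique lift to a concordance of any finite covering $N'$. This defines a map $C(N)\to C(N')$, whose algebraic counterpart is as follows.

**Lemma 1.4.** *A finite covering $X'\to X$ induces a transfer map from the sequence (1) for $X$ to the sequence (1) for $X'$, with these properties.*

1. *For $X=Y/G$ and $X'=Y/H$, where $Y$ is a free $G$-complex and $H\le G$ has finite index, the transfers are natural in $Y$ and transitive in $H$. Together they form a functor of the pair $(Y,H)$.*
2. *On $A(X)$ the transfer pulls back retractive spaces. For connected $X$ and $X'$ it is therefore restriction of scalars along $\mathbb S[\Omega X']\to\mathbb S[\Omega X]$.*
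3. *Under Theorem 1.3 the transfer corresponds to lifting concordances.*

*Proof.* The sequence (1) is constructed in [Wa85, §§3.1–3.3]. It is compared with $h$-cobordisms in [WJR13, §§1.1–1.2]. Every term of these constructions is formed from a category of finite objects: $h$-cobordisms, polyhedra or simplicial sets. Each object either contains $X$ as a deformation retract, or retracts onto $X$ or onto a mapping space $X^{\Delta^n}$. The comparison maps come from forgetful functors, inclusions and geometric realization.

A finite covering of $X$ induces a finite covering of $X^{\Delta^n}$, and of each of these objects. This operation preserves finiteness, cofibrations, weak equivalences and simple maps. It commutes with the comparison functors and with stabilization. It therefore defines compatible transfers on all terms. On retractive spaces it is pull-back, and on $h$-cobordisms it is passage to the covering space. This gives 2 and 3.

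For 1, replace each category for $Y/H$ by the equivalent category of free $H$-equivariant objects over or under $Y$. The transfer becomes restriction of the group action, which is strictly transitive and natural in $Y$. ∎

Given a tower in $\pi_1(X)$, we say that a class *dies* if its transfer to some $X_H$ is zero. It is then zero in all deeper coverings of the tower.

## 2 The Whitehead spectrum in a tower

The aim of this chapter is the following vanishing result.

**Proposition 2.1.** *Let $X$ be a connected CW complex whose fundamental group $G$ is a torsion-free Farrell–Jones group, and let $\mathcal T$ be a tower in $G$. Let $r\ge2$, and suppose that $\pi_i(X)=0$ for $2\le i<r$. Then every element of $\pi_j\mathbf{Wh}(X)$ with $j\le r$ dies.*

The hypotheses are inherited by each $X_H$ with its subtower. In the proof we may therefore replace $X$ by a covering finitely many times. We treat the circle first, then aspherical spaces, then the general case.

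### 2.1 The circle

**Lemma 2.2.** *For each $y\in\pi_j\mathbf{Wh}(S^1)$, the transfer of $y$ to the $n$-fold covering is zero for all sufficiently large $n$.*

*Proof.* The group is zero for $j\le1$. For $j\ge2$, represent $y$ by a family of concordances of $S^1\times D^l$ parametrized by $S^{j-2}$. Identify $D^l\times I$ with the unit half-ball $D_+\subset\mathbb R^{l+1}$, so that the concordances are homeomorphisms of $S^1\times D_+$ fixing $S^1\times(\text{curved boundary})$.

By compactness, their lifts to $\mathbb R\times D_+$ move the $\mathbb R$-coordinate by at most some constant $c$. Identify the $n$-fold covering with $S^1$ by rescaling. The family lifted to this covering then moves the $S^1$-coordinate by at most $c/n$.

Now conjugate by the scaling $x\mapsto sx$ of $D_+$ and extend by the identity, letting $s$ decrease from $1$ to $\varepsilon$. This is a homotopy of the family which does not increase the displacement in $S^1$. At its end, the $D_+$-coordinate is moved by at most $2\varepsilon$.

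For large $n$ the lifted family is thus homotopic into any prescribed neighbourhood of the identity. By local contractibility [EK71], a sufficiently small neighbourhood contracts in $C(S^1\times D^l)$. Lemma 1.4(3) gives the claim. ∎

### 2.2 Aspherical spaces

**Lemma 2.3.** *Let $G$ be a torsion-free Farrell–Jones group with a tower $\mathcal T$. Then every element of $\pi_*\mathbf{Wh}(BG)$ dies.*

*Proof.* For a $G$-set $S$ put
$$\Phi_H(S)=\mathbf{Wh}\bigl((EG\times S)/H\bigr),\qquad\Phi_\infty(S)=\operatorname{hocolim}_{H\in\mathcal T}\Phi_H(S),$$
where the colimit is taken along transfers. By Lemma 1.4(1) these are functors of $S$, and there is a natural transformation $\Phi_G\to\Phi_\infty$.

We claim that $\Phi_\infty(G/C)\simeq0$ if $C$ is trivial or infinite cyclic. If $C$ is trivial, then $(EG\times G)/H$ is a finite union of contractible spaces, so every $\Phi_H(G/C)$ is zero.

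Let $C$ be infinite cyclic. Then $(EG\times G/C)/H$ is a finite disjoint union of homotopy circles. For $H'\subset H$, each component of $(EG\times G/C)/H'$ covers its image with degree $[C\cap H:C\cap H']$, because the subgroups are normal. These degrees are unbounded, since $\mathcal T$ is directed and has trivial intersection. An element of $\pi_*\Phi_H(G/C)$ is a finite tuple of classes in $\pi_*\mathbf{Wh}(S^1)$. By Lemma 2.2 its transfer to some $H'$ vanishes. This proves the claim.

Now consider the commutative square
$$\begin{array}{ccc}
\operatorname{hocolim}_{G/C}\Phi_G(G/C)&\longrightarrow&\Phi_G(G/G)=\mathbf{Wh}(BG)\\
\downarrow&&\downarrow\\
\operatorname{hocolim}_{G/C}\Phi_\infty(G/C)&\longrightarrow&\Phi_\infty(G/G),
\end{array}$$
where $C$ runs through the trivial and the infinite cyclic subgroups.

The upper map is an equivalence. Indeed, the corresponding map for $A$-theory is an equivalence by Theorem 1.2(3). The corresponding map for $X_+\wedge A(*)$ is an equivalence because $\operatorname{hocolim}_{G/C}EG\times_GG/C\simeq BG$.

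The lower left corner is zero by the claim. So the right vertical map is zero on homotopy groups. Its target has homotopy groups $\operatorname{colim}_H\pi_*\mathbf{Wh}(BH)$, and the lemma follows. ∎

### 2.3 The general case

It remains to control the difference between $X$ and $BG$. For this we recall Waldhausen's computation of the first relative $K$-group [Wa78, Proposition 1.2 and §2].

Let $R\to R'$ be a map of connective ring spectra whose fibre $J$ has no homotopy below degree $r-1$, where $r\ge2$. Then the fibre of $K(R)\to K(R')$ has no homotopy below degree $r$. For a square matrix $Z$ over $\pi_{r-1}J$, the element $1+Z\in\pi_{r-1}GL(R)$ defines a class in $\pi_r$ of this fibre. This class depends only on the trace of $Z$, and we denote it by $\langle\operatorname{tr}Z\rangle$. The map $z\mapsto\langle z\rangle$ is additive and surjective.

*Proof of Proposition 2.1.* Let $x\in\pi_j\mathbf{Wh}(X)$ with $j\le r$. By Lemma 2.3 we may assume, after passing to a covering, that $x$ maps to zero in $\pi_j\mathbf{Wh}(BG)$. Then $x$ comes from
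$$\Psi=\operatorname{fib}\bigl(\mathbf{Wh}(X)\to\mathbf{Wh}(BG)\bigr).$$
The transfers are compatible with this fibre sequence, so it suffices to show that the elements of $\pi_j\Psi$ die.

The spectrum $\Psi$ is the cofibre of a map $\Psi_0\to\Psi_1$, where
$$\Psi_0=\operatorname{fib}\bigl(X_+\wedge A(*)\to BG_+\wedge A(*)\bigr),\qquad\Psi_1=\operatorname{fib}\bigl(A(X)\to A(BG)\bigr).$$
The map $X\to BG$ is $r$-connected, so $\Psi_0$ has no homotopy below degree $r$. The fibre $J$ of $\mathbb S[\Omega X]\to\mathbb S[G]$ has its first homotopy group in degree $r-1$, namely $\pi_r(X)\otimes\mathbb ZG$. By Waldhausen's computation, $\pi_j\Psi=0$ for $j<r$. Moreover, $\pi_r\Psi$ is generated by the classes $\langle\alpha g\rangle$ with $\alpha\in\pi_r(X)$ and $g\in G$.

Suppose first that $g=1$. The restriction of the assembly map to $X$ is the composite
$$X\simeq B\Omega X\to BGL_1(\mathbb S[\Omega X])\to A(X).$$
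It sends $\alpha$ to $\langle\alpha\cdot1\rangle$. This class therefore comes from $\Psi_0$ and vanishes in $\pi_r\Psi$.

Suppose next that $g\ne1$, and choose $H\in\mathcal T$ with $g\notin H$. The ring spectrum $\mathbb S[\Omega X]$ is free over $\mathbb S[\Omega X_H]$, with basis indexed by $G/H$. By Lemma 1.4(2), the transfer of $\langle\alpha g\rangle$ is the class of $1+Z$, where $Z$ is the matrix of multiplication by $\alpha g$ in this basis. The non-zero entries of $Z$ occupy the positions of the permutation of $G/H$ given by $g$. Since $H$ is normal and $g\notin H$, this permutation has no fixed point. Hence $\operatorname{tr}Z=0$, and the transfer vanishes.

Every element of $\pi_r\Psi$ is a finite sum of these generators, so it dies. ∎

## 3 Block bundles

In this chapter we prove the topological part of Theorem A.

A *block bundle* with closed manifold fibre $F$ over a finite simplicial complex $K$ is a space $V$ covered by closed subspaces $V_\sigma$, one for each simplex $\sigma$ of $K$. We require that $V_\sigma\cap V_\tau=V_{\sigma\cap\tau}$, and that there are charts $V_\sigma\cong F\times\sigma$ carrying $V_\tau$ onto $F\times\tau$ for each face $\tau$ of $\sigma$. A *block projection* is a map $V\to K$ that sends each $V_\sigma$ into $\sigma$. Any two block projections are homotopic.

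**Proposition 3.1.** *Let $f\colon M\to B$ be a map of closed connected orientable smooth manifolds, with $B$ aspherical and $d=\dim M-\dim B\ge5$. Suppose that $\pi_1(M)$ is a torsion-free Farrell–Jones group and that the homotopy fibre is connected and finitely dominated. Then $f$ is homotopic to the block projection of a block bundle over a triangulation of $B$, with smoothable fibre.*

**Proposition 3.2.** *Let $V\to K$ be a block bundle over a finite connected $k$-dimensional complex. Suppose that its fibre $F$ is connected and smoothable, of dimension at least $\max(2k+7,3k+4)$. Suppose also that:*

- *$\pi_1(V)$ is residually finite;*
- *$\pi_1(F)$ is a torsion-free Farrell–Jones group and injects into $\pi_1(V)$;*
- *$\pi_i(F)=0$ for $2\le i<k$.*

*Then some finite covering $V'\to K'$ has a block projection which is a fibre bundle.*

Proposition 3.1 is an application of Quinn's method. Proposition 3.2 is where the coverings are used, and it does not need an aspherical base.

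### 3.1 Existence

We recall blocked surgery [Qu70], [We94, §3.3]. Let $B$ be a closed oriented triangulated manifold, and let $p\colon E\to B$ be a fibration whose fibre is an oriented finite Poincaré complex of dimension $d\ge5$. Put $m=d+\dim B$. A normal map to $E$ is *dissected* if it is transverse to the subspaces $p^{-1}(\sigma)$. A *dissected homotopy equivalence* is a dissected normal map which is a homotopy equivalence over every simplex. Put
$$\mathcal L_*(p)=\pi_*\operatorname{hocolim}_\sigma\mathbb L\bigl(\mathbb Z[\pi_1(p^{-1}\sigma)]\bigr).$$
We assume that the Whitehead groups involved vanish, so that decorations play no role. Quinn's theory gives the following.

- A dissected normal map of degree one has an obstruction in $\mathcal L_m(p)$. It vanishes exactly when there is a dissected normal bordism to a dissected homotopy equivalence.
- Every element of $\mathcal L_{m+1}(p)$ is the obstruction of a dissected normal bordism from a given dissected homotopy equivalence to another one.
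- The assembly map $\mathcal L_*(p)\to L_*(\mathbb Z[\pi_1E])$ sends these obstructions to Wall's surgery obstructions.

*Proof of Proposition 3.1.* Let $p\colon E\to B$ be the fibration associated with $f$, let $X$ be its fibre, and let $\lambda\colon M\to E$ be the canonical homotopy equivalence. Put $\pi=\pi_1(M)$ and $G=\pi_1(X)$. Since $B$ is aspherical, $G$ is a subgroup of $\pi$. The space $X$ is a Poincaré complex of dimension $d$ by [Go79]. It is homotopy finite by Theorem 1.2(1).

We first show that the assembly map is an isomorphism. There is a fibration $B\pi\to B$ with fibre $BG$, and its restriction over a simplex has the same fundamental group as the restriction of $p$. Consider
$$B\pi_+\wedge\mathbb L(\mathbb Z)\simeq\operatorname{hocolim}_\sigma\,(B\pi|_\sigma)_+\wedge\mathbb L(\mathbb Z)\longrightarrow\operatorname{hocolim}_\sigma\mathbb L\bigl(\mathbb Z[\pi_1(p^{-1}\sigma)]\bigr)\longrightarrow\mathbb L(\mathbb Z\pi).$$
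The first arrow is an equivalence by Theorem 1.2(2) for $G$. The composite is an equivalence by the same theorem for $\pi$. Hence the second arrow is an equivalence.

Make $\lambda$ into a dissected normal map by transversality. Its surgery obstruction is zero, since it is a homotopy equivalence. By injectivity of assembly, there is a dissected normal bordism from $\lambda$ to a dissected homotopy equivalence. By surjectivity of assembly, we may prolong this bordism so that its surgery obstruction in $L_{m+1}(\mathbb Z\pi)$ is zero. Its other end is still a dissected homotopy equivalence, say $M_1\to E$.

Surgery turns the bordism into an $h$-cobordism, which is a product because $\mathrm{Wh}(\pi)=0$. Thus $M\cong M_1$, compatibly with the maps to $E$ up to homotopy.

Since $\mathrm{Wh}(G)=0$, the relative $s$-cobordism theorem shows, by induction over the simplices, that the parts of $M_1$ lying over the simplices are the blocks of a block bundle. Let $F$ be its fibre. The interior of a top-dimensional block is an open subset of the smooth manifold $M$ of the form $F\times\mathbb R^k$. So $F$ is smoothable by the product structure theorem [KS77, Essay I]. ∎

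### 3.2 Straightening

For a compact manifold $N$ we define a $\Delta$-set $Q(N)$. Its $i$-simplices are the bundle projections $N\times\Delta^i\to\Delta^i$ under which the preimage of each face $\tau$ is $N\times\tau$, and which agree with the standard projection on $\partial N\times\Delta^i$.

This is the usual model of the quotient $\widetilde{\mathrm{Top}}(N)/\mathrm{Top}(N)$ of block homeomorphisms by homeomorphisms [Ha78]. It satisfies the Kan condition and has a single vertex. A finite covering $N'\to N$ induces a transfer $Q(N)\to Q(N')$, given by composition with $N'\times\Delta^i\to N\times\Delta^i$.

**Lemma 3.3.** *Let $N$ be a compact connected smoothable manifold with $\dim N\ge\max(2k+7,3k+4)$. Suppose that $\pi_1(N)$ is a torsion-free Farrell–Jones group with a tower, and that $\pi_i(N)=0$ for $2\le i<k$. Then every element of $\pi_jQ(N)$ with $j\le k-1$ dies.*

*Proof.* Define $P(N)$ in the same way as $Q(N\times I)$, but require the projection to be standard only on $(N\times0\cup\partial N\times I)\times\Delta^i$. Restriction to $N\times1$ gives Hatcher's fibration
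$$Q(N\times I)\longrightarrow P(N)\longrightarrow Q(N).$$
The space $P(N)$ is the quotient of the group of block concordances by $C(N)$. The group of block concordances is contractible, so $\pi_jP(N)\cong\pi_{j-1}C(N)$. We obtain exact sequences
$$\pi_{j-1}C(N)\longrightarrow\pi_jQ(N)\longrightarrow\pi_{j-1}Q(N\times I).$$
They commute with transfers, since projections pull back and block concordances lift uniquely.

We argue by induction on $j$, for all $N$ at once. The case $j=0$ is trivial. Let $x\in\pi_jQ(N)$ with $1\le j\le k-1$. By induction its image in $\pi_{j-1}Q(N\times I)$ dies. After passing to a covering, $x$ therefore comes from $\pi_{j-1}C(N)$.

By Theorem 1.3 and Lemma 1.4(3), we have $\pi_{j-1}C(N_H)\cong\pi_{j+1}\mathbf{Wh}(N_H)$ for every $H$, compatibly with transfers. Since $j+1\le k$, Proposition 2.1 with $r=k$ shows that $x$ dies. ∎

*Proof of Proposition 3.2.* Put $\pi=\pi_1(V)$. A normal subgroup $\pi'$ of finite index determines a covering $V'\to V$, and its image in $\pi_1(K)$ determines a covering $K'\to K$. Then $V'$ is a block bundle over $K'$. Its blocks are the components of the preimages of the blocks of $V$, and its fibre $F'$ is the covering of $F$ belonging to $\pi_1(F)\cap\pi'$.

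We show by induction on $j$ that, for a suitable $\pi'$, there is a block projection over the $j$-skeleton of $K'$ which is a fibre bundle over every closed simplex. For $j\le1$ the charts provide one.

Suppose that such a projection $q$ is given for some $j$ with $1\le j<k$. Let $\sigma$ be a $(j+1)$-simplex of $K'$, and choose a chart $V'_\sigma\cong F'\times\sigma$. The restriction of $q$ over $\partial\sigma$ is then a map $\partial\Delta^{j+1}\to Q(F')$. Its class $x_\sigma\in\pi_jQ(F')$ vanishes exactly when $q$ extends to a bundle projection over $\sigma$.

Let $\pi''$ run through the normal subgroups of finite index in $\pi$ that are contained in $\pi'$. Since $\pi$ is residually finite and $\pi_1(V'_\sigma)$ injects into it, the groups $\pi_1(V'_\sigma)\cap\pi''$ form a tower in $\pi_1(V'_\sigma)$. By Lemma 3.3, the class $x_\sigma$ dies in this tower. There are only finitely many simplices $\sigma$, so one subgroup $\pi''$ kills all the classes $x_\sigma$.

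Lift $q$ to the corresponding block bundle $V''\to K''$. Let $\tilde\sigma$ be a lift of $\sigma$. Since $\pi''$ is normal, $V''_{\tilde\sigma}$ is the covering of $V'_\sigma$ that belongs to $\pi_1(V'_\sigma)\cap\pi''$, whichever lift is chosen. In the lifted chart, the obstruction over $\tilde\sigma$ is the transfer of $x_\sigma$, which is zero. So the lifted projection extends over the $(j+1)$-skeleton.

After finitely many steps we obtain a block projection which is a bundle over every closed simplex. Such a map is a fibre bundle. ∎

## 4 Smooth bundles

We now pass from topological to smooth bundles, and then prove Theorem A. Only coverings of the base are needed for the first step.

**Proposition 4.1.** *Let $p\colon M\to B$ be a topological bundle with closed connected $d$-dimensional manifold fibre, where $M$ and $B$ are closed smooth manifolds. Suppose that $B$ is aspherical of dimension $k$ with good fundamental group, that (c) holds, and that $d$ is even or $k\le4$. Then the pull-back of $p$ to some finite covering of $B$ is homotopic to a smooth bundle.*

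### 4.1 Smoothing the fibres

**Lemma 4.2.** *Let $V$ be a local system of finite abelian groups on $M$, and let $i>d$. Then each class in $H^i(M;V)$ vanishes after pull-back to some finite covering of $B$.*

*Proof.* Consider the Serre spectral sequence $H^a(B;H^b(F;V))\Rightarrow H^{a+b}(M;V)$, where $F$ is the fibre. The groups $H^b(F;V)$ are finite, and they are zero for $b>d$. In total degree $i>d$, only terms with $a\ge1$ occur. By goodness these terms vanish in the colimit over the finite coverings of $B$. Since directed colimits are exact, the lemma follows. ∎

*Proof of Proposition 4.1.* The vertical tangent microbundle $T^v$ is classified by a map $M\to B\mathrm{Top}(d)$. The isomorphism $TM\cong T^v\oplus p^*TB$ and the given smooth structures provide a stable vector bundle structure on $T^v$. This gives a map
$$M\longrightarrow B\mathrm{Top}(d)\times^h_{B\mathrm{Top}}BO.\tag{2}$$

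Suppose that (2) lifts to $BO(d)$. By fibrewise smoothing theory [KS77, Essay V], [BuL74], the lift determines a smooth structure on $M$ for which $p$ is a smooth bundle. This structure induces the same stable vector bundle structure on $TM$ as the given one. The two smooth structures are therefore isotopic [KS77, Essay IV]. So $p$ is homotopic to a smooth bundle for the given structure.

The obstructions to lifting (2) lie in the groups $H^{j+1}(M;\pi_j\Theta)$ with $j\le d+k-1$, where
$$\Theta=\operatorname{fib}\bigl(\mathrm{Top}(d)/O(d)\to\mathrm{Top}/O\bigr).$$
The space $\Theta$ is $d$-connected [KS77, Essay V], and the homotopy groups of $\mathrm{Top}/O$ are finite.

For $i\ge1$, Morlet's theorem gives
$$\pi_{d+i}\bigl(\mathrm{Top}(d)/O(d)\bigr)\cong\pi_iB\mathrm{Diff}_\partial(D^d).$$
By (c), the degrees $i\le k-1$ lie in the concordance stable range. In that range these groups are finitely generated [Dw80]. They are finite unless $d$ is odd and $4$ divides $i$ [FH78].

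Under our hypotheses, then, all obstructions lie in cohomology groups of degree greater than $d$ with finite coefficients. By Lemma 4.2 we can kill them one after another by finite coverings of $B$. ∎

### 4.2 Proof of Theorem A

Suppose that $f$ virtually fibres. Since $B$ is aspherical, the homotopy fibre of $f$ is equivalent to a disjoint union of covering spaces of $M$, so it is finite-dimensional. It has finitely many components, and each of them is finitely covered by a space with the homotopy type of a closed manifold. It is therefore of finite type, and hence finitely dominated.

Conversely, suppose that the homotopy fibre is finitely dominated. Then $f_*\pi_1(M)$ has finite index in $\pi_1(B)$. After passing to a finite covering of $f$, we may assume that $\pi_1(M)$ is torsion-free, that $M$ and $B$ are orientable, and that the homotopy fibre is connected.

By Proposition 3.1, $f$ is homotopic to a block projection with smoothable fibre $F$. Since $B$ is aspherical, $\pi_1(F)$ injects into $\pi_1(M)$, and $\pi_i(F)\cong\pi_i(M)$ for $i\ge2$. So Proposition 3.2 applies, and $f$ virtually fibres topologically. The smooth statement follows from Proposition 4.1. ∎

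The Corollary follows at once. For $k=2$, condition (b) is empty, condition (c) reads $\dim M\ge13$, and surface groups are good. For aspherical $M$, condition (b) holds for every $k$.

## 5 Base spaces of dimension two, three and five

In this chapter we prove Theorem B. Each example starts from a fibration with finite fibre on which an additive obstruction has infinite order. We then pass to closed manifolds. The obstructions are those of Dwyer, Weiss and Williams and of Bismut and Lott; compare the examples in [St12].

### 5.1 Passing to closed manifolds

Let $E\to B$ be a fibration over a closed orientable aspherical manifold, with finite connected fibre $Y$. Let $W$ be a smooth regular neighbourhood of a finite model of $E$ in a Euclidean space of large dimension. Put
$$M_1=\partial W,\qquad M_2=W\cup_{\partial W}W.$$
Both manifolds map to $E$ by highly connected maps, and hence map to $B$.

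**Lemma 5.1.** *The homotopy fibres $F_1$ and $F_2$ of $M_1\to B$ and $M_2\to B$ are finitely dominated. Fibrewise over $B$, the space $F_2$ is the homotopy push-out of $Y\leftarrow F_1\to Y$.*

*Proof.* The second statement holds because homotopy fibres commute with homotopy push-outs over $B$.

Put $G=\pi_1(Y)=\pi_1(F_1)$. Apply Lefschetz duality for $W$ and Poincaré duality for $\pi_1(B)$. They show that $C_*(\widetilde W,\partial\widetilde W)$ is equivalent over $\mathbb ZG$ to a shift of the dual of $C_*(\widetilde Y)$. So $C_*(\partial\widetilde W)$ is finitely dominated over $\mathbb ZG$. Since $G$ is finitely presented, $F_1$ is finitely dominated by Wall's criterion. The same then holds for $F_2$. ∎

Consequently, any invariant $w$ of fibrations that is additive under fibrewise homotopy push-outs satisfies
$$w(M_1)+w(M_2)=2\,w(E).\tag{3}$$

### 5.2 Tori

Fix a space $X$. Consider a fibration over $B$ with finite fibres, together with a map from its total space to $X$. Its $A$-theory Euler characteristic gives a class
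$$w\in[B,\Omega^\infty\mathbf{Wh}(X)].$$
This class is additive and natural under pull-back. By the topological index theorem of [DWW03], the Euler characteristic of a bundle of compact topological manifolds lifts along the assembly map. So $w=0$ for such a bundle.

Let $k\in\{2,3\}$, and put $X=S^{k-1}\vee S^2$ and $R=\mathbb S[\Omega X]$. The two spheres define classes $x\in\pi_{k-2}R$ and $y\in\pi_1R$. For $k=2$, the class $x$ is the generator of $\pi_1(X)$, viewed as a unit of $\pi_0R$. Let
$$u=1+xy\in\pi_{k-1}GL_1(R)=\pi_kBGL_1(R).$$

**Lemma 5.2.** *The image of $u$ in $\pi_k\mathbf{Wh}(X)$ has infinite order.*

*Proof.* Map $X$ to $K(\mathbb Z,k-1)\times K(\mathbb Z,2)$ by the two fundamental classes. The loop space of the target is a simplicial abelian group, and its rational group ring $\Lambda$ is a simplicial commutative ring. The ring $\pi_*\Lambda$ is $\mathbb Q[x^{\pm1}]\otimes\Lambda_{\mathbb Q}(y)$ for $k=2$, and the exterior algebra $\Lambda_{\mathbb Q}(x,y)$ for $k=3$.

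The determinant defines a homomorphism $\pi_kA(X)\to\pi_{k-1}\Lambda$, which sends $u$ to $xy$. The groups $\pi_iA(*)$ are finite for $1\le i\le4$. So the source of the assembly map in degree $k$ is rationally $H_k(X;\mathbb Q)$. For $k=3$ this is zero. For $k=2$ it is spanned by the class of $S^2$, whose determinant is $y$. In neither case does a non-zero multiple of $xy$ lie in the image. ∎

*Proof of Theorem B(1) and B(2).* For large $n$, the homotopy automorphisms of $Y=X\vee S^n$ over and under $X$ have the same homotopy groups as $GL_1(R)$ in low degrees. So $u$ defines a fibration over $S^k$ with fibre $Y$, together with a map from its total space to $X$. By Waldhausen's description $\Omega^\infty A(X)\simeq\mathbb Z\times BGL(R)^+$, its invariant $w$ is $\pm u$.

Let $E\to T^k$ be the pull-back along a map of degree one. Maps of non-zero degree from a torus to $S^k$ are injective on rational cohomology. By Lemma 5.2, $w(E)$ therefore has infinite order, and so does its pull-back to every finite covering of $T^k$.

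Form $M_1$ and $M_2$ as in Section 5.1. For both values of $k$ their fundamental group is $\mathbb Z^3$, so (a) holds. Their homotopy fibres have fundamental group $\mathbb Z$ or $1$, and so are homotopy finite.

Let $k=2$. By (3), at least one of the classes $w(M_i)$ is non-zero. The corresponding map to $T^2$ is not homotopic to a bundle. This proves B(1).

Let $k=3$. The homotopy fibres are simply connected, so every finite covering of $M_i$ is pulled back from $T^3$. If both maps virtually fibred, they would both fibre over a common finite covering of $T^3$. There (3) would give $2w(E)=0$, a contradiction. This proves B(2). ∎

The example for $k=2$ does fibre after a finite covering, by Theorem A. The proof of Proposition 2.1 shows why: its obstruction is $\langle\alpha g\rangle$ with $g=x\ne1$, and it disappears once the loop $x$ is unwrapped.

### 5.3 A smooth obstruction

A flat real vector bundle $V$ over $B$ has a Borel class $c(V)\in H^5(B;\mathbb R)$, which is additive in exact sequences. For a fibration with finite fibre $F$, put
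$$w=\sum_j(-1)^jc\bigl(H^j(F;\mathbb R)\bigr).$$
This invariant is additive by the Mayer–Vietoris sequence. By the theorem of Bismut and Lott [BiL95], it vanishes for smooth bundles of closed manifolds.

*Proof of Theorem B(3).* For large $N$, the class $c$ is non-zero in $H^5(SL_N(\mathbb Z);\mathbb R)$ [Bo74]. By Gaifullin's theorem [Ga08], a multiple of any five-dimensional integral homology class is represented by a map from a finite covering $B$ of the five-dimensional Tomei manifold.

This $B$ is a closed orientable aspherical smooth manifold. Its fundamental group has finite index in a right-angled Coxeter group. It is therefore residually finite, good and a Farrell–Jones group. We obtain a representation $\rho\colon\pi_1(B)\to SL_N(\mathbb Z)$ whose Borel class is non-zero in $H^5(B;\mathbb R)$. This class remains non-zero in all finite coverings.

Let $Y$ be a wedge of $N$ spheres of large dimension $n$. The obstructions to realizing $\rho$ as the monodromy of a fibration with fibre $Y$ have coefficients in groups of matrices over the stable stems $\pi_i^s$ with $i\ge1$. These groups are finite. By goodness, after replacing $B$ by a finite covering, there is such a fibration $E\to B$. It has $w(E)=\pm c(\rho)\ne0$.

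The manifolds $M_1$ and $M_2$ have fundamental group $\pi_1(B)$, so their finite coverings are pulled back from $B$. They satisfy (a), (b) and (c). By (3), at least one of the two maps $M_i\to B$ has $w\ne0$. That map does not virtually fibre smoothly. By Theorem A its fibre dimension is odd. ∎
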